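\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\fa}{\mathfrak a}\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\V}{\mathbb V}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}\newcommand{\cR}{\mathcal R}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\quad$\Box$\medskip}

\begin{document}
\title[Spectral isolation of symmetric spaces]{Polynomial systems, resonances, and the spectral isolation of compact symmetric spaces}
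\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact Riemannian symmetric space is spectrally isolated: a metric that is sufficiently $C^2$-close to the symmetric one, and has the same Laplace spectrum, is isometric to it. Nothing is assumed about the rank, the de Rham decomposition, or the symmetries of the competing metric. A sequence of counterexamples would have a smooth limiting direction, which we encode by equivariant polynomial systems. Resonances between high eigenvalues force the components of these systems to vanish on certain hyperplanes. The Killing equation for the limiting direction then has rational solutions, whose poles are controlled by an orbit decomposition. What remains comes from spherical factors, and is obstructed at second order.
\end{abstract}
\maketitle

\section{Introduction}

A basic problem of spectral geometry is to decide which Riemannian manifolds can be recognised from the eigenvalues of their Laplacian. The natural candidates are those with the most symmetry, and the first question about them is a local one. A metric $g$ on a closed manifold is {\em spectrally isolated} if it has a neighbourhood in which every metric with the same spectrum (on functions, and with multiplicities) is isometric to $g$. Gordon and Sutton \cite{GS} asked whether a compact symmetric space is spectrally isolated within some larger natural class of metrics; see also \cite{GSS}.

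Here we show that every compact symmetric space is isolated within the class of {\em all} smooth metrics. This is Theorem \ref{main}, and by Corollary \ref{ctwo} the neighbourhood may be taken in the $C^2$ topology. In this generality the statement has to be local, because there are isospectral flat tori \cite{Mil}. Nor does it pass to nearby metrics, since there are isospectral deformations arbitrarily close to a round sphere \cite{Gor}.

Isolation among all metrics was proved in constant curvature by Tanno \cite{Tan}, Kuwabara \cite{Kuw} and Sharafutdinov \cite{Sha}, and there is recent progress in variable negative curvature \cite{DDRO}. For compact symmetric spaces of non-constant curvature, the published results known to us restrict the competing metrics. These are left-invariant in \cite{GSS}, belong to the known homogeneous families in \cite{LR}, and are K\"ahler in the characterisation of $\mathbb{CP}^m$ in \cite{LX}. (Within their classes the last two results are global.)

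The linearised problem has its own history. Guillemin \cite{Gui} showed that the derivative of an isospectral deformation has mean zero over each maximal flat torus. Gasqui and Goldschmidt \cite{GG} proved that on many spaces this forces it to be a Lie derivative of the metric, but they also found spaces where it does not \cite{GG2}. A stronger condition is {\em zero energy}, which asks for mean zero over each closed geodesic. The tensors of zero energy on projective spaces, quadrics and various Grassmannians were determined by Michel, Tsukamoto, and Gasqui and Goldschmidt; see \cite{GG,EG}.

Our approach to this condition has a parallel in work of \v Cap, Gover and Hammerl \cite{CGH}. They integrate a projective first BGG equation along the geodesics through one point, and find that its normal solutions are polynomial systems. Questions about zero loci thereby become questions about algebraic sets and group orbits. The Killing operator $D$, whose range consists of the trivial deformations, is a first BGG operator, and in Section \ref{poly} we study the inhomogeneous equation $Du=h$. Along the geodesics through a point of a symmetric space this becomes a linear equation between polynomial systems. Zero energy provides a rational solution, and the algebraic set that matters is now its polar locus. From the orbits in that locus we deduce that the poles can be removed, except for those caused by spherical factors; see Proposition \ref{zero}.

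Section \ref{spec} treats the spectrum. Following the scheme of \cite{Sha}, we use heat invariants to extract a limiting direction from a sequence of isospectral metrics. The main step, Proposition \ref{res}, is that this direction has zero energy. The usual wave trace argument meets the difficulty that closed geodesics of equal length may cancel, so we work with individual eigenvalues. Near a resonant hyperplane, a perturbation of size $t$ with non-zero energy moves eigenvalues of frequency $N$ by about $t^2N^4$. This effect is familiar for periodic Schr\"odinger operators \cite{FKT}. The spectrum of a product can have arbitrarily small gaps, so one such shift is not a contradiction. We compare several very different frequencies, and show that the shifts cannot all occur. Spherical factors are then excluded at second order, and Section \ref{ex} gives examples.

\section{The Killing operator and polynomial systems}\label{poly}

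\subsection{Symmetric spaces}\label{sym}
Let $(M,g)$ be a compact connected symmetric space of dimension $n\ge2$; the circle needs no discussion. Write $U$ for the identity component of the isometry group and $G$ for its complexification. Let $H$ be the complexified stabiliser of a point $o$, and $\theta$ the associated involution. Thus $\fg=\fh\oplus\fp$ with $\fp=T_oM\otimes\C$. Fix a maximal abelian subspace $\fa_0\subset T_oM$, with complexification $\fa$, torus $T=\exp\fa$, centraliser $L\subset G$, restricted roots $\Sigma$ and Weyl group $W$. Let $\Lambda\subset\fa^*$ be the character lattice of $T/(T\cap H)$. We have \cite{Hel,Tak}
\begin{equation}\label{std}
H=H^0(T\cap H),\quad L=(L\cap H)T,\quad 2\Sigma\subset\Lambda,\quad
\frac{\langle\nu,\alpha\rangle}{\langle\alpha,\alpha\rangle}\in\Z
\end{equation}
for $\nu\in\Lambda$ and $\alpha\in\Sigma$. We write $G_\xi$, $\fp_\xi$, and so on, for centralisers of an element $\xi$.

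We need the following results of Kostant and Rallis \cite{KR}. These, and Lemmas \ref{kill} and \ref{wall} below, hold for any connected reductive $G$ with an involution, and any open subgroup $H$ of $G^\theta$.
\begin{itemize}
\item[(a)] Restriction identifies $\cI:=\C[\fp]^H$ with $\C[\fa]^W$, and $\C[\fp]$ is free over $\cI$. So the quotient map $\chi:\fp\to\fa/W$ is flat. The Jordan parts of $\xi\in\fp$ lie in $\fp$; the semisimple part is $H$-conjugate into $\fa$ and determines $\chi(\xi)$.
\item[(b)] For $\xi\in\fp$ one has $\dim H\xi=\frac12\dim G\xi=\dim\fp-\dim\fp_\xi$.
\item[(c)] There is an $\mathfrak{sl}_2$-triple $(e_0,s_0,f_0)$ with $f_0=\theta e_0$, $s_0\in\fa$, and $\alpha(s_0)=2$ for all simple $\alpha\in\Sigma$. A $G$-conjugate $(e,s,f)$ with $e,f\in\fp$ and $s\in\fh$ is called {\em principal}. The span of $e_0,s_0,f_0$ contains a principal triple. If $\fg$ is semisimple, each $\xi\in\fp$ with $\dim\fp_\xi=\dim\fa$ lies in $e+\fp_f$ for some principal triple.
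\end{itemize}

\subsection{Tensor fields as polynomial systems}
We view a symmetric tensor field as a function on $TM$ that is polynomial on the fibres. The Killing operator $D$ is then the derivative along the geodesic flow. Let $\varphi$ be a $U$-finite field, and let $\V$ be the dual of the span of its translates. Evaluation at $\xi\in T_oM$ defines $F(\xi)\in\V$, and
$$\varphi(x\xi)=\langle\varphi,xF(\xi)\rangle,\qquad x\in U.$$
We call $F$ the {\em polynomial system} of $\varphi$. It lies in the space $\cM$ of $H$-equivariant polynomial maps $\fp\to\V$, which by (a) is a free graded $\cI$-module. The geodesics through $o$ are the curves $\exp(t\xi)o$, so
$$(DF)(\xi)=\xi\, F(\xi).$$
The restriction $F|_\fa$ determines $F$, and takes values in $\V^{L\cap H}$. It is therefore a sum of components $F_\nu$ of weights $\nu\in\Lambda$, and $(DF)_\nu=\nu F_\nu$.

\medskip\noindent{\bf Definition:} The system $F$ has {\em zero energy} if $F_\nu$ vanishes on $\ker\nu$ for every $\nu\in\Lambda$; in particular $F_0=0$. A smooth field has zero energy if the systems of all its $U$-isotypic components do.

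\medskip
Integration over a closed geodesic with velocity $\xi\in\fa_0$ picks out the $F_\nu(\xi)$ with $\nu(\xi)=0$, which explains the name. Only the algebraic condition will be used.

For an indivisible root $\alpha$, let $\delta_\alpha\in\cI$ restrict to $\prod_{\beta\in W\alpha}\beta$. It generates the ideal of invariants that vanish on $\fa^\alpha:=\ker\alpha$. Let $\delta$ be the product of the distinct $\delta_\alpha$. The set $\{\delta\ne0\}$ is $H\times_{N_H(\fa)}\fa^{\rm reg}$, so each $N_H(\fa)$-equivariant polynomial map $\fa\to\V$ extends to an element of $\cM[1/\delta]$. If $F$ has zero energy we thus obtain $u\in\cM[1/\delta]$ with
\begin{equation}\label{rat}
u|_\fa=\sum_{\nu\neq0}F_\nu/\nu,\qquad Du=F.
\end{equation}
We aim to remove the poles of $u$ by adding solutions of the homogeneous equation.

\subsection{Solutions of the homogeneous equation}
The construction here uses ideas of Borho and Kraft \cite{BK} and Knop \cite{Kno}; for related work on Killing tensors see \cite{MN,KT}. Let $\fn$ be the sum of the positive root spaces, put $P=L\exp\fn$, and set
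$$Y=G\times_P(\fa+\fn)\ \supset\ Y_0=G\times_P\fn=T^*(G/P).$$
The map $\mu:Y\to\fg$, $[x,\xi]\mapsto x\xi$, is proper. The nilpotent $e_0$ is even and $P$ is its Jacobson--Morozov parabolic. Hence $Ge_0\cap\fn=Pe_0$ is dense in $\fn$, and $G_{e_0}\subset P$ \cite{CM}. So for a principal triple
\begin{equation}\label{one}
\mu^{-1}(e)\ \mbox{ is a single point.}
\end{equation}

\begin{lemma}\label{kill}
Let $m=\dim\V^L$. Then $\dim\V^{G_e}=m$, and $\cM$ has an $\cI$-basis $\kappa_1,\kappa_2,\dots$ with $D\kappa_i=0$ for $i\le m$.
\end{lemma}
\pf The map $Y_0\to\overline{Ge}$ is proper and birational, and the boundary of $Ge$ has codimension at least two. So $\C[Y_0]=\C[Ge]$, and evaluation at $\mu^{-1}(e)$ identifies the equivariant maps $Y_0\to\V$ with $\V^{G_e}$. Since $Y_0$ has trivial canonical bundle, $H^i(Y_0,\mathcal O)=0$ for $i>0$ by \cite{GR}. Filter the polynomials on $\fa+\fn$ by powers of the ideal generated by $\fa^*$. The vanishing shows that the associated graded ring of $\C[Y]$ is $\C[\fa]\otimes\C[Y_0]$. Thus the equivariant maps $Y\to\V$ form a free $\C[\fa]$-module, with a homogeneous basis $\psi_i$ whose values at $\mu^{-1}(e)$ are a basis of $\V^{G_e}$. The rank is $m$, because the part of $Y$ over $\fa^{\rm reg}$ is $G/L\times\fa^{\rm reg}$.

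Using representatives of $W$ in $H$, define $\kappa_i\in\cM[1/\delta]$ by
$$\kappa_i(a)=|W|^{-1}\sum_{w\in W}\psi_i([w,w^{-1}a]),\qquad a\in\fa.$$
These values lie in $\V^L$, so $D\kappa_i=0$. Where $\delta(\xi)\ne0$, the vector $\kappa_i(\xi)$ is an average of values of $\psi_i$ on $\mu^{-1}(\xi)$. As $\mu$ is proper, $\kappa_i$ is locally bounded on $\fp$ and hence polynomial. By \eqref{one} and properness, $\kappa_i(e)=\psi_i(\mu^{-1}(e))$. The ideal $\cI_+$ of invariants without constant term vanishes at $e$. So the homogeneous elements $\kappa_1,\dots,\kappa_m$ are independent modulo $\cI_+\cM$, and extend to a basis. \epf

\subsection{The orbit decomposition over a wall}\label{orb}
Let $\alpha$ be an indivisible root and $G'$ the centraliser of $\fa^\alpha$. Primes will denote objects belonging to $G'$, with $H'=G'\cap H$ and with $\alpha$ as simple root. Note that $L'=L$. There is an orthogonal splitting $\fp'=\fa^\alpha\oplus\fq$, where $\dim\fq=1+\dim\fn'\ge2$. The invariants of $H'$ are generated by $(\fa^\alpha)^*$ and the quadratic form $Q$ of $\fq$, so the nilpotent elements of $\fp'$ form the null cone $\cC\subset\fq$.

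Take a principal triple $(e',s',f')$ in the span of $e_0',s_0',f_0'$. By (b) the orbit $H'e'$ is open in $\cC$, and
\begin{equation}\label{cent}
\fp'_{e'}=\fa^\alpha\oplus\C e'.
\end{equation}
If $\dim\fq\ge3$ then $\cC$ is irreducible. Otherwise $\cC=\C e'\cup\C f'$.

Call $a\in\fa^\alpha$ {\em generic} if each root, or weight of $\V$, that vanishes at $a$ vanishes on $\fa^\alpha$. The fibre of $\chi$ through such an $a$ is $H(a+\cC)$, and by flatness it is a complete intersection. At $a+\eta$, for $0\ne\eta\in\cC$, the map $\chi$ is a submersion, since $dQ\neq0$ there and the stabiliser of $a$ in $W$ is generated by the reflection in $\alpha$. So the fibre is reduced. Consequently, for $p_i\in\cI$,
\begin{equation}\label{ind}
\textstyle\sum p_i\kappa_i=0\mbox{ on }a+\cC\quad\Longrightarrow\quad p_i(a)=0\mbox{ for all }i.
\end{equation}

\begin{lemma}\label{wall}
Suppose that $\alpha\notin\Lambda$. If $F\in\cM$ and $\delta_\alpha F\in D\cM$, then $F\in D\cM$.
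\end{lemma}
\pf First, $H'e'$ is dense in $\cC$. Indeed there is $x\in T\cap H$ with $x^\alpha=-1$, and if $\dim\fq=2$ this exchanges the two null lines.

Next we show that $H'_{e'}$ meets every component of $G'_{e'}$. Each component contains an element $c$ centralising the triple, and therefore $e_0',s_0',f_0'$. Then $c\in L$, so $c=yx$ with $y\in L\cap H$ and $x\in T$. The span of the triple is $\theta$-stable, so $x^2=\theta(c)^{-1}c$ also fixes $e_0'$. Thus $x^{2\alpha}=1$. By \eqref{std} and the hypothesis, $2\alpha$ is primitive in $\Lambda$, so its kernel in $T/(T\cap H)$ is connected. Hence $c\in H\exp\fa^\alpha$. As $\exp\fa^\alpha$ is connected and central in $G'$, the claim follows.

Let $\xi=a+e'$ with $a$ generic. A vector killed by $\xi$ is killed by $a$ and by $e'$, and so by $\fa^\alpha$. If it is also fixed by $H'_{e'}$, then by \eqref{cent} and the claim it lies in $\V^{G'_{e'}}$. This space has dimension $m$, by Lemma \ref{kill} for $G'$. All the vectors $\kappa_i(\xi)$ are independent, by \eqref{ind} and density, so the first $m$ of them span it. Now write $\delta_\alpha F=Dv$ and $v=\sum p_i\kappa_i$. Then $v(\xi)\in\V^{G'_{e'}}$, whence $p_i(a)=0$ for $i>m$. These $p_i$ are thus divisible by $\delta_\alpha$, and $F=D\sum_{i>m}(p_i/\delta_\alpha)\kappa_i$. \epf

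\subsection{Exceptional walls}
Call an indivisible root $\gamma$ {\em exceptional} if $\gamma\in\Lambda$. By \eqref{std} it pairs evenly with every coroot. So its irreducible component $\Sigma_1\subset\Sigma$ has type $C_r$, with $r\ge1$, and $W\gamma=\{\pm\gamma_1,\dots,\pm\gamma_r\}$ is the set of long roots of $\Sigma_1$. Let $\fg_1=\fh_1\oplus\fp_1$ be the corresponding semisimple ideal. Again by \eqref{std}, $\bigoplus\Z\gamma_i$ is an orthogonal direct summand of $\Lambda$. The unit lattice of $M$ splits in the same way, and so the simply connected space belonging to $\fg_1$ is a direct factor of $M$. For $r=1$ this factor is a round sphere.

Let $z=\exp x$, where $x\in\fa_0\cap\fg_1$ has $\gamma_i(x)=\pi\sqrt{-1}$ for all $i$. All roots, and all elements of $\Lambda$, take the values $\pm1$ on $z$. So $z^2$ is central and fixes $o$, whence $z^2=1$ and $z\in G^\theta$. By \eqref{std}, $z$ normalises $H$. The involution
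$$(\tau F)(\xi)=zF(z^{-1}\xi)$$
of $\cM$ commutes with $D$ and $\cI$, and $(\tau F)_\nu=z^\nu F_\nu$. The $\tau$-even systems are those equivariant for $H\cup zH$, and for this larger group $\gamma$ is not exceptional. When $r=1$, $\tau$ is induced by the antipodal map of the sphere.

\begin{lemma}\label{height}
Let $\gamma$ be exceptional and $v\in\cM$. Suppose that $\delta_\gamma$ divides $Dv$ but not $v$, and that $\gamma^l$ divides $v|_\fa$. Then $v$ has degree at least $l(2r-1)$ in the variables of $\fp_1$.
\end{lemma}
\pf We may take $\gamma$ to be the highest root of $\Sigma_1$, which has height $2r-1$. Use Section \ref{orb} with $\alpha=\gamma$. As in the last proof, the values of $v$ on $\fa^\gamma+\cC$ are killed by $\fa^\gamma$. Also $v|_{\fp'}$ vanishes to order $l$ along $\fa^\gamma$, since $H'\fa$ is dense in $\fp'$. Both properties pass to the parts of $v$ that are homogeneous in $\fp_1$. So we may assume that $v$ is homogeneous in $\fp_1$, of degree $d$, and still not divisible by $\delta_\gamma$. By \eqref{ind}, after possibly replacing the triple by $(f',-s',e')$, we have $w:=v(a+e')\ne0$ for some generic $a$. Write $a+e'=\xi+a_2$, where $\xi\in\fp_1$ and $a_2$ commutes with $\fg_1$.

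For the rest of the proof $G$, $P$, $\fa$, $\fn$ and $s_0$ refer to $\fg_1$. Let $\V_+$ be the sum of the eigenspaces of $s_0/2$ with eigenvalue at least $l(2r-1)$. The set
$$\mathcal Z=G\big((\fa+\fn)\times\V_+\big)\subset\fg_1\times\V$$
is closed, because $G/P$ is complete, and it is stable under scaling either factor. By equivariance, the part of $w$ of degree $i\ge l$ in $e'$ has $s'$-eigenvalue $2i$. Conjugate $(e',s',f')$ to $(e_0',s_0',f_0')$ inside the group generated by their span. This fixes $a$, takes $e'$ into $\fn$, and takes that part of $w$ to a vector of weight $i\gamma$. Hence $(\xi,w)\in\mathcal Z$.

By \eqref{cent} and (c), $\xi\in e+(\fp_1)_f$ for a principal triple $(e,s,f)$ of $\fg_1$. For $t>0$ we have $t^{-s/2}\in H$, and $\xi_t:=t\,(t^{-s/2}\xi)\to e$ as $t\to0$. Let $w_b$ be the non-zero component of $w$ with the largest $s/2$-eigenvalue $b$. Since $v(\xi_t+a_2)=t^d\,t^{-s/2}w$ stays bounded, $b\le d$. On the other hand $(e,w_b)=\lim(\xi_t,t^b\,t^{-s/2}w)$ lies in $\mathcal Z$, and by \eqref{one} this forces $b\ge l(2r-1)$. \epf

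\subsection{Deformations of zero energy}
Write $M=M_0\times\prod_iS_i$, where the $S_i$ are round spheres of dimension at least two and $M_0$ has no such direct factor. A field on $S_i$ is {\em odd} if pull-back by the antipodal map changes its sign. We identify vector fields with one-forms, and multiply these as functions on $TM$.

\begin{proposition}\label{zero}
A smooth divergence-free symmetric $2$-tensor of zero energy has the form
\begin{equation}\label{form}
h=\sum_ih^{(i)},\qquad h^{(i)}=\sigma_i+2\sum_a\vartheta_{ia}Z_{ia}.
\end{equation}
Here $\sigma_i$ and $\vartheta_{ia}$ are odd divergence-free fields on $S_i$, of ranks two and one, and the $Z_{ia}$ are Killing fields of the complementary factor. In particular $h=0$ if $M=M_0$.
\end{proposition}
\pf The fields \eqref{form} are divergence-free and form a closed subspace of $C^\infty$. Divergence-free fields are orthogonal to the range of $D$. So it suffices to put a $U$-finite field of zero energy in this form, modulo the range of $D$. We may assume that its system $F$ is even or odd for each of the commuting involutions $\tau$.

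By \eqref{rat}, a power of $\delta$ multiplies $F$ into $D\cM$. Lemma \ref{wall} cancels the non-exceptional factors of this power. Applied to $H\cup zH$, it also cancels the exceptional factors for which $F$ is even. Thus $qF=Dv$, where $v$ has the same parities as $F$, and $q$ is a product of powers of those $\delta_\gamma$ for which $F$ is odd. Take $q$ minimal. If $q=1$ we are done. Otherwise $v_0=0$ by oddness, so $v/q$ is the solution $u$ of \eqref{rat}, which is linear on $\fa$. Let $\delta_\gamma$ occur in $q$ with exponent $j\geq1$. Lemma \ref{height}, with $l=2j$, gives $2j(2r-1)\le2rj+1$. Hence $r=1$, and $M=S\times M''$ with $\delta_\gamma$ a multiple of the metric $g_S$ of the sphere.

Now return to functions on $TM$. Let $\cR_S$ be the algebra of $U$-finite symmetric tensors on $S$. Let $\cR''$ be that of $M''$, with the other factors of $q$ inverted. Then $u$ has a non-zero polar part
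$$[u]\in(\cR_S[1/g_S]/\cR_S)\otimes\cR'',$$
which is killed by $D=D_S+D''$. As $u$ is linear on $\fa$, we have $u=u_{10}+u_{01}$ according to bidegree. So $D''[u_{01}]=0$ and $D''[u_{10}]=-D_S[u_{01}]$, and therefore $(D'')^2[u]=0$. Since $D''$ multiplies each weight component by its weight, $[u]$ has weight zero along $M''$, and $D''[u]=0$. In particular $F$ is even for all the other involutions, and $q$ has no other factors. The kernel of $D''$ consists of constants in degree zero and of Killing fields in degree one. So, up to a polynomial, $u=u_S+\sum u_aZ_a$ with odd $u_S,u_a\in\cR_S[1/g_S]$ and independent Killing fields $Z_a$. Modulo the range of $D$ our field is therefore $D_Su_S+\sum(D_Su_a)Z_a$, and its coefficients are odd tensor fields on $S$. We may replace these by their divergence-free parts, because $D(\phi Z_a)=(d\phi)Z_a$ for a function $\phi$ on $S$. \epf

\section{Isospectral metrics near a symmetric metric}\label{spec}

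In Sections \ref{lim}--\ref{sph} we suppose that there are metrics $g_j=g+h_j$, isospectral but not isometric to $g$, with $h_j\to0$ in $C^\infty$. By the slice theorem \cite{Ebi} (see also \cite{Sha}) we may assume that the $h_j$ are divergence-free. Positive constants $c,C$ are independent of $j$, and of the frequency $N$ introduced below.

\subsection{The limiting direction}\label{lim}
We regard $\Lambda$ as a lattice in $\fa_0$, by $\nu(\xi)=\sqrt{-1}\langle\nu,\xi\rangle$. The space $L^2(M)$ is the sum of inequivalent irreducible $U$-modules $\cH_\lambda$, whose highest weights are the dominant $\lambda\in\Lambda$. Write $d_\lambda$ for their dimensions and $\Pi_\lambda$ for the projections, with $\Pi_\lambda=0$ if $\lambda$ is not dominant. An invariant differential operator of even order acts on $\cH_\lambda$ by a polynomial in $\lambda$, whose leading part is the principal symbol. For the Laplacian $\Delta$ this is $E_\lambda=|\lambda+\rho|^2-|\rho|^2$, where $\rho$ is half the sum of the positive roots with multiplicities. See \cite{Hel,Tak}. A bar will denote the average over $U$.

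Conjugation by the square root of the ratio of volume forms turns the Laplacian of $g+h$ into a self-adjoint operator $\Delta+B(h)$ on $L^2(M,g)$. The coefficients of $B(h)$ are smooth functions of the $2$-jet of $h$. Its linear part $A(h)$ has principal symbol $-h$. Put $B_j=B(h_j)$.

Let $\Pi^E$ project onto the whole eigenspace of $\Delta$ for $E=E_\lambda$, and let $R=(\Delta-E)^{-1}(1-\Pi^E)$. If $(\Delta+B_j)\phi=E\phi$ and $j$ is large, then $\phi=(1+RB_j)^{-1}\Pi^E\phi$ and $\Pi^EB_j\phi=0$. The two multiplicities of $E$ agree, so
\begin{equation}\label{fesh}
\Pi^EB_j(1+RB_j)^{-1}\Pi^E=0.
\end{equation}
Thus the function
$$\Phi_\lambda(h)=d_\lambda^{-1}\tr\big(\Pi_\lambda B(h)(1+RB(h))^{-1}\Pi_\lambda\big)$$
vanishes at $h_j$ for large $j$. It is smooth near $0$ in $C^2$, and invariant under $U$ and the antipodal maps of the $S_i$. (Traces over irreducible subspaces are also the tool in \cite{GSS}.)

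\begin{proposition}\label{limit}
Put $t_j=\|h_j\|_{L^2}$. Along a subsequence, $h_j/t_j$ converges in $C^\infty$ to a divergence-free tensor $h\ne0$, and $\bar h_j/t_j^2$ converges to an invariant tensor $k$. Moreover $\Pi_\lambda A(h)\Pi_\lambda=0$ for all $\lambda$.
\end{proposition}
\pf The differential $d\Phi_\lambda$ at $0$ sends $h_j$ to the eigenvalue of $A(\bar h_j)$ on $\cH_\lambda$. Finitely many of these functionals separate the invariant tensors. So $\Phi_\lambda(h_j)=0$ gives
\begin{equation}\label{mean}
|\bar h_j|\le C\|h_j\|_{C^2}^2 .
\end{equation}
For $l\ge3$ the $l$th heat invariant is a non-zero multiple of
$$\int\big((l^2-l-1)|\nabla^{l-2}\Sc|^2+2|\nabla^{l-2}\Ric|^2\big)+J,$$
where $J$ is the integral of a polynomial in the curvature and its first $l-3$ derivatives \cite{Gil}. The first integral vanishes for $g$. The functional $J$ involves only the $(l-1)$-jet of the metric, and $dJ(h_j)=dJ(\bar h_j)$ by invariance. For $l>n/2+3$, isospectrality and \eqref{mean} therefore give
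$$\|\nabla^{l-2}\Ric(g_j)\|_{L^2}^2\le C|J(g_j)-J(g)|\le C\|h_j\|^2_{H^{l-1}}.$$
Here $\nabla^{l-2}\Ric(g_j)$ differs from its linearisation by $o(\|h_j\|_{H^l})$. On divergence-free tensors the linearised Ricci operator has the injective symbol $h\mapsto\frac12(|\zeta|^2h+(\tr h)\,\zeta\otimes\zeta)$. Elliptic estimates yield $\|h_j\|_{H^l}\le C_l\|h_j\|_{H^{l-1}}$, and then interpolation yields $\|h_j\|_{H^l}\le C_lt_j$. With \eqref{mean} this gives both limits. For the last claim divide \eqref{fesh} by $t_j$. \epf

We keep this subsequence and put $A=A(h)$. The coefficients of $B_j/t_j$ converge in $C^\infty$ to those of $A$, and the coefficients of $\bar B_j$ are $O(t_j^2)$.

\subsection{Matrix elements at high frequency}
The space of second order operators is a $U$-module, and the isotypic components of an operator with smooth coefficients decrease rapidly. A component of a given type can map $\cH_\lambda$ non-trivially to $\cH_{\lambda+\nu}$ only if $\nu$ is a weight of that type. Hence, for every $l$,
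\begin{equation}\label{decay}
\|\Pi_{\lambda+\nu}B_j\Pi_\lambda\|\le C_l\,t_j(1+|\lambda|)^2(1+|\nu|)^{-l}.
\end{equation}
Lower bounds come from the polynomial systems. Fix an isotypic component $\varphi$ of $h$, with system $F$. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm.

\begin{lemma}\label{lower}
There is a finite set $\Omega\subset\Lambda$ with the following property. Suppose that $\xi\in\fa_0$, and that $F_\nu(\xi)\ne0$ for some $\nu\perp\xi$. If $N$ is large, and $\lambda$ is dominant and at bounded distance from $N\xi$, then there is $\nu\in\Omega\setminus\{0\}$ with $\nu\perp\xi$ and
$$\|\Pi_{\lambda+\nu}A\Pi_\lambda\|_2^2\ge c\,d_\lambda N^4.$$
\end{lemma}
\pf Put $m_\nu=d_\lambda^{-1}N^{-4}\|\Pi_{\lambda+\nu}A(\varphi)\Pi_\lambda\|_2^2$. These numbers are bounded, and they vanish outside a finite set $\Omega$ that depends only on $\varphi$. Put $w_\nu=\int_U|\langle\varphi,xF_\nu(\xi)\rangle|^2dx$, which is positive when $F_\nu(\xi)\neq0$.

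The operator $X=(\operatorname{ad}\Delta)^lA(\varphi)$ has order $l+2$, and its principal symbol is $2^lD^l\varphi$ up to a constant of modulus one. The number $d_\lambda^{-1}\|X\Pi_\lambda\|_2^2$ is the eigenvalue on $\cH_\lambda$ of the average of $X^*X$. Dividing it by $4^lN^{2l+4}$, and using $E_{\lambda+\nu}-E_\lambda=2N\langle\nu,\xi\rangle+O(1)$, we find
$$\sum_\nu\langle\nu,\xi\rangle^{2l}m_\nu=\int_U|D^l\varphi(x\xi)|^2dx+o(1)=\sum_\nu\langle\nu,\xi\rangle^{2l}w_\nu+o(1)$$
for every $l\geq0$. Take an even polynomial that equals $1$ at $0$ and vanishes at the finitely many other values $\langle\nu,\xi\rangle$ involved. It shows that $\sum_{\nu\perp\xi}m_\nu\to\sum_{\nu\perp\xi}w_\nu>0$. Different isotypic components are orthogonal for $\|\cdot\|_2$, so replacing $A(\varphi)$ by $A$ can only increase $m_\nu$. Finally $m_0=0$ by Proposition \ref{limit}. \epf

\subsection{Resonances}
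We come to the main step.

\begin{proposition}\label{res}
The tensor $h$ has zero energy.
\end{proposition}
\pf Let $F$ be as above. If $F_0\ne0$, choose a dominant $\xi$ with $F_0(\xi)\ne0$ that is orthogonal to no non-zero element of $\Lambda$. This contradicts Lemma \ref{lower}.

Suppose next that $F_\nu$ does not vanish on $\nu^\perp$, where $\nu\neq0$, and let $\omega$ generate $\Lambda\cap\mathbb R\nu$. The projection of $\Lambda$ to $\nu^\perp$ is a lattice. By the Borel--Cantelli lemma there is thus $\xi\in\nu^\perp$ with $F_\nu(\xi)\ne0$ and
\begin{equation}\label{dio}
|\langle\xi,\nu'\rangle|\ge c|\nu'|^{-n}\qquad\mbox{for all }\nu'\in\Lambda\setminus\Z\omega.
\end{equation}
Using $W$ we may assume that $\xi$ is dominant. If $\xi$ lies on a wall then, by \eqref{dio}, that wall is $\omega^\perp$, and we choose the sign of $\omega$ so that it points into the chamber.

\smallskip\noindent{\em Step 1: an isolated group of eigenvalues.}
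For large $N$ choose $\lambda_0\in\Lambda$ at bounded distance from $N\xi$, such that the points $\lambda_p=\lambda_0+p\omega$ satisfy
$$E_{\lambda_p}=\mbox{const}+|\omega|^2(p+x)^2,\qquad |x|\le\tfrac12 .$$
If $p_1$ is a large fixed integer, then $\lambda_{p_1}$ is dominant for large $N$. Apply Lemma \ref{lower} to it. Since $A$ is symmetric, we obtain integers $1\le p<p'\le C$ with
\begin{equation}\label{big}
\|\Pi_{\lambda_{p'}}A\Pi_{\lambda_p}\|_2^2\ge c\,d_{\lambda_{p_1}}N^4 .
\end{equation}
The numbers $E_{\lambda_p}$ and $E_{\lambda_{p+1}}$ differ by at least $2|\omega|^2$, and at most one other $E_{\lambda_i}$ lies between them. So between them there is a gap, of length at least $|\omega|^2$, in the set of all $E_{\lambda_i}$.

Let $\cB$ be the set of dominant $\lambda_i$ below this gap. Let $\cB'$ be the set of all other dominant weights within distance $N^{1/(n+3)}$ of $N\xi$. Then $\cB$ is at bounded distance from $N\xi$, $\lambda_p\in\cB$, and $\lambda_{p'}\in\cB'$. For $\lambda\in\cB$ and $\lambda'=\lambda+\nu'\in\cB'$ we have $E_{\lambda'}-E_\lambda=2N\langle\xi,\nu'\rangle+O(|\nu'|^2)$. With \eqref{dio}, and the choice of the gap, this gives
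\begin{equation}\label{gap}
\begin{aligned}
E_{\lambda'}-E_\lambda&\ge|\omega|^2&&\mbox{if }\nu'\in\Z\omega,\\
|E_{\lambda'}-E_\lambda|&\ge cN|\nu'|^{-n}&&\mbox{if }\nu'\notin\Z\omega.
\end{aligned}
\end{equation}
Let $\Pi$ and $\Pi'$ be the sums of the $\Pi_\lambda$ over $\cB$ and over $\cB\cup\cB'$, and let $d$ be the rank of $\Pi$. By Weyl's dimension formula, $d$ is comparable to $d_{\lambda_{p_1}}$ and $d\le CN^n$.

\smallskip\noindent{\em Step 2: the mean shift.}
Fix $0<\beta\le\frac14$. Write $t=t_j$, with $j$ large, and suppose that $t^{-\beta}\le N\le t^{-1/4}$. Consider the matrix $\Pi'(\Delta+B_j)\Pi'$ on the range of $\Pi'$. The perturbation has norm $O(tN^2)=o(1)$. The $E_\lambda$, $\lambda\in\cB$, lie in an interval of bounded length, which by \eqref{gap} is at distance at least $c$ from the other unperturbed eigenvalues. Perturbation theory \cite[Ch.~II]{Kat} shows that this group moves to eigenvalues $\varepsilon_1,\dots,\varepsilon_d$ with
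$$\sum_a\varepsilon_a-\sum_{\cB}d_\lambda E_\lambda=\tr(\Pi B_j)-\sum_{\cB\times\cB'}\frac{\|\Pi_{\lambda'}B_j\Pi_\lambda\|_2^2}{E_{\lambda'}-E_\lambda}+O(d\,t^3N^6).$$
Here $\tr(\Pi B_j)=\tr(\Pi\bar B_j)=O(d\,t^2N^2)$. By \eqref{decay} and \eqref{gap}, the terms with $\nu'\notin\Z\omega$ sum to $O(d\,t^2N^3)$. The remaining terms are non-negative, with sum $O(d\,t^2N^4)$. One of them is at least $c\,d\,t^2N^4$, by \eqref{big} and since $B_j/t\to A$. Thus
\begin{equation}\label{shift}
c\,t^2N^4\le\frac1d\Big(\sum_{\cB}d_\lambda E_\lambda-\sum_a\varepsilon_a\Big)\le C\,t^2N^4.
\end{equation}

A unit eigenvector for $\varepsilon_a$ has the form
$$\phi=\psi+\sum_{\cB\times\cB'}\frac{\Pi_{\lambda'}B_j\Pi_\lambda\psi}{E_\lambda-E_{\lambda'}}+O(t^2N^4),$$
where $\psi=\Pi\psi$ is bounded and all terms lie in the range of $\Pi'$. We have $(\Delta+B_j-\varepsilon_a)\phi=(1-\Pi')B_j\phi$. By \eqref{decay} the first two terms of $\phi$ contribute $O(N^{-l})$ to this, for every $l$, and hence $O(t^3)$. The last contributes $O(t^3N^6)$. So $\varepsilon_a$ is within $O(t^3N^6)=o(t^2N^4)$ of an eigenvalue of $g_j$. By isospectrality this eigenvalue is $E_{\mu_a}$ for some $\mu_a\in\Lambda$, and $|\mu_a|\le CN$.

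In a basis of $\Lambda$, let $y(\lambda)\in\Z^q$ be the vector of all monomials of degree one or two in the coordinates of $\lambda$. Then $E_\lambda=\ell(y(\lambda))$ for a fixed real linear form $\ell$. By \eqref{shift}, the vector $y=d^{-1}(\sum_\cB d_\lambda y(\lambda)-\sum_ay(\mu_a))$ satisfies
\begin{equation}\label{vec}
d\,y\in\Z^q,\qquad |y|\le CN^2,\qquad c\,t^2N^4\le\ell(y)\le C\,t^2N^4 .
\end{equation}

\smallskip\noindent{\em Step 3: comparison of frequencies.}
Put $K=q(n+2)+3$ and $\beta=K^{-q}/4$. For one large $j$, apply Step 2 at the frequencies $N_0=t^{-\beta}$ and $N_i=N_{i-1}^K$, $1\le i\le q$. We obtain non-zero vectors $y_0,\dots,y_q\in\mathbb Q^q$. Let $y_i$ be the first that depends linearly on its predecessors, say $y_i=\sum_{l<i}c_ly_l$. A non-zero maximal minor of $(y_0,\dots,y_{i-1})$ has modulus at least $cN_{i-1}^{-qn}$, by the bound on the denominators. Cramer's rule then gives $|c_l|\le CN_i^2N_{i-1}^{q(n+2)}$. Applying $\ell$ and using \eqref{vec}, we get
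$$t^2N_i^4\le C\,t^2N_i^2N_{i-1}^{q(n+2)+4}.$$
Since $2K>q(n+2)+4$, this is false for large $j$. \epf

\subsection{Spherical factors}\label{sph}
Propositions \ref{zero} and \ref{res} show that $h$ has the form \eqref{form}. If $M$ has no spherical factor this is already a contradiction. The general case needs one more step.

\begin{proposition}\label{van}
The tensor $h$ vanishes.
\end{proposition}
\pf For each $i$ we may take the $\vartheta_{ia}$ real and orthonormal for the normalised measure of $S_i$. Let $g_{i,t}$ be $g_{S_i}+t\sigma_i$, rescaled to have constant volume. As $\sigma_i$ is odd, the scale factor is $1+O(t^2)$. For $X$ tangent to $S_i$, and $X''$ tangent to the complementary factor, put
$$g^{(i)}_t(X+X'')=g_{i,t}(X)+\Big|X''+t\sum_a\vartheta_{ia}(X)Z_{ia}\Big|^2 .$$
This is a curve of metrics on $M$ with constant volume and initial velocity $h^{(i)}$.

Let $\Phi$ be the volume or one of the $\Phi_\lambda$. Dividing $\Phi(h_j)-\Phi(0)=0$ by $t_j^2$ gives $d\Phi(k)+\frac12d^2\Phi(h,h)=0$ in the limit. The tensor $h^{(i)}$ is odd for the $i$th antipodal map and even for the others, so the Hessian has no cross terms. Write $\Phi^{(i)}$ for the coefficient of $t^2$ in $\Phi(g_t^{(i)}-g)$. Subtracting from $k$ the averages of the $\frac12\ddot g_0^{(i)}$, we obtain an invariant tensor $k'$ with
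\begin{equation}\label{sec}
d\Phi(k')+\sum_i\Phi^{(i)}=0
\end{equation}
for all these $\Phi$. The volume gives $\tr k'=0$.

We now use those $\lambda$ for which $\cH_\lambda$ consists of functions on a single one of the factors $M_0,S_1,S_2,\dots$. Suppose first that this factor is not $S_i$. The Laplacian of $g_t^{(i)}$ preserves $L^2(S_i)\otimes\cH_\lambda$. It acts there as $E_\lambda$ plus the connection Laplacian of $d-t\sum\vartheta_{ia}Z_{ia}$ over $(S_i,g_{i,t})$. The $\vartheta_{ia}$ are orthonormal and divergence-free. So, up to $O(t^3)$, its lowest $d_\lambda$ eigenvalues are those of $E_\lambda-t^2\sum_aZ_{ia}^2$ on $\cH_\lambda$. To the same order $\Phi_\lambda$ is their mean shift. Hence
$$\Phi_\lambda^{(i)}=-d\Phi_\lambda(b_i),\qquad\mbox{where}\quad b_i=\sum_a\overline{Z_{ia}\otimes Z_{ia}}\ \ge0.$$
If the factor is $S_i$, then $d\Phi_\lambda(b_i)=0$, and $\Phi_\lambda^{(i)}$ is the coefficient of $t^2$ in the mean of the eigenvalues of $(S_i,g_{i,t})$ near $E_\lambda$. Put $b=\sum b_i$. Then \eqref{sec} says that $k'-b$ has no component along $M_0$, so that $k'-b=\sum c_ig_{S_i}$. It also says that $\Phi_\lambda^{(i)}=c_iE_\lambda$ for every $\lambda$ belonging to $S_i$.

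Consider the curve $(1+c_it^2)g_{i,t}$ on $S_i$. The first variation of its Laplacian has no diagonal blocks, because $\sigma_i$ is odd. We have just seen that each group of eigenvalues has mean shift $O(t^3)$. By Duhamel's formula, the first two derivatives of the heat trace vanish at $t=0$. The heat expansion may be differentiated in parameters \cite[Ch.~2]{BGV}. Thus the volume, $\int\Sc$, and
$$\int\big(5\Sc^2-2|\Ric|^2+2|{\rm Rm}|^2\big)=\int\big(3\Sc^2+6|\Ric|^2+2\mathcal G\big)$$
are constant up to $O(t^3)$, where $\mathcal G=|{\rm Rm}|^2-4|\Ric|^2+\Sc^2$. The volume gives $c_i=0$. So $k'=b$ and $\tr b=0$, whence all the $Z_{ia}$ vanish.

It remains to prove an infinitesimal form of Tanno's theorem. Scale $S_i$ to be the unit sphere, of dimension $m$. The gradient of $\int\mathcal G$ is the Lovelock tensor $\mathcal L({\rm Rm},{\rm Rm})$, a contraction of two curvature tensors with a generalised Kronecker delta \cite{Lov}. Let ${\rm Rm}_0$ be the tensor of constant curvature one formed from $g_{i,t}$. Then $\mathcal L({\rm Rm},{\rm Rm}_0)$ is a constant multiple of the Einstein tensor, and $\mathcal L({\rm Rm}_0,{\rm Rm}_0)$ of the metric. So, for suitable constants, the gradient of $\int(\mathcal G+c'\Sc+c'')$ is $\mathcal L({\rm Rm}-{\rm Rm}_0,{\rm Rm}-{\rm Rm}_0)=O(t^2)$. Therefore $\int\mathcal G$ is also constant up to $O(t^3)$, and
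$$\int\big(3(\Sc-m(m-1))^2+6|\Ric-(m-1)g_{i,t}|^2\big)=O(t^3).$$
Thus the divergence-free tensor $\sigma_i$ solves the linearisation of $\Ric=(m-1)g$. The trace of this equation is $\Delta\tr\sigma_i=(m-1)\tr\sigma_i$, and $m-1$ is not an eigenvalue. So $\tr\sigma_i=0$, and the equation becomes $\nabla^*\nabla\sigma_i+2\sigma_i=0$. Hence $\sigma_i=0$. \epf

\subsection{The isolation theorem}
Proposition \ref{van} contradicts Proposition \ref{limit}, so the sequence $g_j$ does not exist. We have proved the following.

\begin{theorem}\label{main}
Let $(M,g)$ be a compact connected Riemannian symmetric space. Then $g$ has a $C^\infty$-neighbourhood, in the space of all smooth metrics on $M$, in which every metric isospectral to $g$ is isometric to $g$.
\end{theorem}

\begin{corollary}\label{ctwo}
The neighbourhood may be taken in the $C^2$ topology. A $C^2$-continuous path of smooth isospectral metrics through $g$ consists of metrics isometric to $g$.
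\end{corollary}
\pf A set of isospectral metrics on $M$ with uniformly bounded sectional curvature is precompact in $C^\infty$, modulo diffeomorphisms \cite{Zho}. Suppose that $g_j\to g$ in $C^2$, with $g_j$ isospectral but not isometric to $g$. Then pull-backs of a subsequence converge smoothly. The limit is isometric to $g$, by uniqueness of Gromov--Hausdorff limits, and this contradicts Theorem \ref{main}. On a path, the set of parameters at which the metric is isometric to $g$ is therefore open. It is closed by continuity of the Gromov--Hausdorff distance. \epf

\section{Examples}\label{ex}

\subsection{Irreducible spaces}
Theorem \ref{main} applies to $\mathbb{CP}^m$, $\mathbb{HP}^m$ and the Cayley plane, to all real, complex and quaternionic Grassmannians, and to the exceptional spaces. For $\mathbb{CP}^m$ the competing metric need not be K\"ahler, or even Hermitian. The theorem also covers the reduced Grassmannian of $3$-planes in $\mathbb R^6$, where Guillemin's condition has non-trivial solutions \cite{GG2}. In our notation that condition is $F_0=0$, and it is the resonances with $\nu\ne0$ that exclude these solutions. Group manifolds, for which the statement is conjectured in \cite{GSS}, are a special case; the proof does not use a group structure on $M$.

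\subsection{Products}
On a product such as $\mathbb{CP}^2\times\mathbb{HP}^2\times S^2\times S^1$ the scales of the factors may be chosen freely. They may, for instance, have Liouville ratios, in which case the spectrum has extremely small gaps. This is the situation for which Step 3 in the proof of Proposition \ref{res} is needed. On the same space every tensor of the form \eqref{form} has zero energy, so Section \ref{sph} is needed as well.

\medskip\noindent{\bf Remark:} Averaging over $U$ is essential in \eqref{mean} and in Step 2. The argument therefore does not treat quotients of $M$ that are only locally symmetric.

\end{document}
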